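# Sharp nonlinear transverse stability of cnoidal waves of arbitrary amplitude for the KP equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every cnoidal wave we determine exactly which Bloch and transverse wavenumbers are unstable for KP-I. We prove that this criterion decides nonlinear orbital stability on every rectangular torus carrying the wave, apart from finitely many transverse periods for each longitudinal period. For KP-II we prove nonlinear orbital stability in $L^2$ on all these tori. The KP-II result extends to the isospectral set of any periodic KdV profile of class $H^{1/2}$.

## 1. Introduction

We consider
$$u_t+6uu_x+u_{xxx}=3\sigma\,\partial_x^{-1}u_{yy},\tag{1}$$
with $\sigma=1$ (KP-I) or $\sigma=-1$ (KP-II). On the torus $\mathbb T_{X,Y}=\mathbb R/X\mathbb Z\times\mathbb R/Y\mathbb Z$, solutions are real, their $x$-mean is independent of $y$, and $\partial_x^{-1}$ is the primitive of mean zero. We write $\langle f\rangle$ for the mean of a periodic function, $\|f\|^2=\langle|f|^2\rangle$, and $H_u=-\partial_x^2-u$.

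Up to translations and Galilean transformations, every nonconstant $y$-independent periodic traveling wave is a stationary solution
$$U(x)=2e_1+2g\,\mathrm{cn}^2\big(\sqrt{e_2-e_0}\,x;k\big),\qquad g=e_2-e_1,\quad k^2=\frac{g}{e_2-e_0},$$
where $e_0<e_1<e_2$ and $e_0+e_1+e_2=0$. Thus $g$ is half the wave height. Let $L$ be the minimal period and $K=2\pi/L$.

For $\gamma\in\mathbb R$, let $L^2_\gamma$ consist of the locally square integrable $W$ with $W(x+L)=e^{i\gamma L}W(x)$, and with mean zero if $\gamma\in K\mathbb Z$. The linearization of KP-I at $U$, on perturbations $e^{i\ell y}W(x)$, is
$$\mathcal AW=-W'''-6(UW)'-3\ell^2\partial_x^{-1}W,\qquad W\in L^2_\gamma .$$

### Previous results

Haragus [H] treated waves of small amplitude $a$. Her transverse wavenumber is $\ell_H=\sqrt3\,\ell/K^2$. For KP-I she proved spectral instability at $\gamma=0$ exactly when $0<\ell_H^2<a^2/12+O(a^4)$. For $\gamma\neq0$ she found an unstable window of width $O(a)$, under a smallness condition depending on $\gamma$.

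For large waves, Johnson and Zumbrun [JZ] gave a long-wave instability criterion. Hakkaev, Stanislavova and Stefanov [HSS] proved that every cnoidal wave is spectrally unstable for KP-I at some transverse period. Earlier, Kuznetsov, Spector and Fal'kovich [KSF] and Spector [S] obtained explicit eigenfunctions and growth rates by the dressing method and studied their completeness.

For KP-II, Haragus, Li and Pelinovsky [HLP] proved spectral and linear stability at all amplitudes, and stated nonlinear orbital stability as an open problem. Nonlinear transverse results are known for the line soliton [RT, MT]. Nonlinear stability of cnoidal waves is known within the KdV equation; see [DK, BdR].

### Results

Let $E_1(p)<E_2(p)$ be the two lowest eigenvalues of $H_U$ on functions with $\psi(x+L)=e^{ipL}\psi(x)$. Define
$$\ell_-(\gamma)=\max_{p\in\mathbb R}\big(E_1(p+\gamma)-E_1(p)\big),\qquad \ell_+(\gamma)=\min_{p\in\mathbb R}\big(E_2(p+\gamma)-E_1(p)\big).$$
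In particular, $\ell_-(0)=0$ and $\ell_+(0)=g$.

**Theorem 1 (KP-I spectrum).** For every $U$ and $\gamma$, $\ell_-(\gamma)<\ell_+(\gamma)$. If $\ell_-(\gamma)<\ell<\ell_+(\gamma)$, the spectrum of $\mathcal A$ is imaginary except for two simple eigenvalues $\lambda,-\bar\lambda$ with $\operatorname{Re}\lambda>0$. For every other $\ell>0$ it is imaginary.

For small waves $g=|a|/6+O(|a|^3)$ and $K=1+O(a^2)$. The exact threshold $\ell=g$ therefore recovers Haragus's expansion.

Define the energy norm and the distance to the orbit of $U$ by
$$\|u\|_{\mathcal E}^2=\big\langle u^2+u_x^2+3(\partial_x^{-1}u_y)^2\big\rangle,\qquad d(u)=\min_{x_0}\|u-U(\cdot-x_0)\|_{\mathcal E}.$$

**Theorem 2 (KP-I, nonlinear).** Let $X=NL$ with $N\ge1$ an integer, let $Y>0$, and put $\mathcal G=\frac{2\pi}X\mathbb Z\times\frac{2\pi}Y\mathbb Z_{>0}$.

(a) Suppose $\ell_-(\gamma)<\ell<\ell_+(\gamma)$ for some $(\gamma,\ell)\in\mathcal G$. Then KP-I has a global smooth solution on $\mathbb T_{X,Y}$ that depends on $y$ and converges in $C^\infty$ to translates of $U$ as $t\to\pm\infty$. Hence $U$ is orbitally unstable in $L^2$, even under perturbations that are small in $C^\infty$.

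(b) Suppose $\ell\notin[\ell_-(\gamma),\ell_+(\gamma)]$ for all $(\gamma,\ell)\in\mathcal G$. Then there are $C,\delta>0$ such that every smooth solution on $\mathbb T_{X,Y}$ with $d(u(0))\le\delta$ satisfies $d(u(t))\le C\,d(u(0))$ throughout its interval of existence.

For $N=1$, the wave is thus stable if $Y<2\pi/g$ and unstable if $Y>2\pi/g$. For any $N$, case (a) holds when $Y>2\pi/g$. So only finitely many borderline values of $Y$ remain, and we do not treat them.

For real $X$-periodic $q\in L^2$ and $p\in\mathbb R$, let $\lambda_1(q,p)\le\lambda_2(q,p)\le\cdots$ be the eigenvalues of $H_q$ on functions with $\psi(x+X)=e^{ipX}\psi(x)$. Let $\operatorname{Iso}(q)$ be the set of real $X$-periodic $L^2$ potentials with the same $\lambda_j(\cdot,p)$ for all $j,p$.

**Theorem 3 (KP-II, nonlinear).** Let $X,Y>0$ and let $q\in H^{1/2}(\mathbb R/X\mathbb Z)$ be real. For every $\varepsilon>0$ there is $\delta>0$ such that every smooth KP-II solution on $\mathbb T_{X,Y}$ with $\|u(0)-q\|<\delta$ satisfies
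$$\sup_t\ \operatorname{dist}_{L^2}\big(u(t),\operatorname{Iso}(q)\big)\le\varepsilon .$$
In particular, every cnoidal wave is orbitally stable in $L^2(\mathbb T_{NL,Y})$ for all $N$ and $Y$.

This estimate passes to $C_tL^2$ limits of smooth solutions, hence to Bourgain's global $L^2$ solutions [B]. See [HST] for general periods.

Theorem 1 removes the smallness assumptions from both main theorems of [H] and gives exact thresholds. Its eigenfunctions go back to [KSF, S]. The main new results are Theorems 2 and 3. The latter solves the problem of [HLP] for doubly periodic perturbations.

## 2. Preliminaries

Put $\alpha=-i$ for KP-I and $\alpha=1$ for KP-II. Equation (1) has the Lax form
$$\partial_t\mathcal L_u=[B_u,\mathcal L_u],\qquad \mathcal L_u=\alpha\partial_y+H_u,\quad B_u=-4\partial_x^3-6u\partial_x-3u_x-3\alpha(\partial_x^{-1}u_y).\tag{2}$$
Our conserved quantities are Floquet eigenvalues of $\mathcal L_u$, as in Krichever's theory [Kr].

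Set $H=H_U$, $V=U/2$, $e_*=\langle V\rangle$ and $R(E)=\prod_j(E-e_j)$. Then $V'^2=-4R(V)$. We use the following classical facts about the Lamé operator $H$; see [NMPZ, MO, Ho].

**Spectrum.** The spectrum of $H$ on the line is $[e_0,e_1]\cup[e_2,\infty)$. By Hochstadt's theorem, every real, locally integrable, periodic potential with this spectrum is a translate of $U$.

**Floquet solutions.** Let $S(E)$ be the space of solutions of $H\psi=E\psi$, and let $T_E$ be translation by $L$ on it. The operator $B_U$ acts on $S(E)$ as $(4E-2U)\partial_x+U'$.

For each point $P=(E,s)$ of the curve $s^2=R(E)$ there is a nonzero $\psi_P\in S(E)$, unique up to a factor, with $B_U\psi_P=4is\psi_P$. It satisfies $T_E\psi_P=e^{ip_PL}\psi_P$, where $p_P$ is defined modulo $K$. At $E=e_j$, $T_E$ is a nontrivial Jordan block. With $P^*=(E,-s)$ we have $p_{P^*}\equiv-p_P$ and
$$\frac{\psi_P'}{\psi_P}=\frac{is-V'/2}{E-V},\qquad \psi_P\psi_{P^*}=\frac{E-V}{E-e_*},\qquad c_P:=\frac{dE}{dp}=\frac{2s}{E-e_*}.\tag{3}$$
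The middle identity fixes our normalization when $E\ne e_*$.

**Quasimomentum.** The branch with $p(E)=\sqrt E+o(1)$ at infinity maps the upper half-plane conformally onto the first quadrant minus a slit $\{K/2+ih:0<h\le h_*\}$. The gap $(e_1,e_2)$ goes to the two sides of the slit, and $e_*$ goes to its tip.

**Real points.** The number $p_P$ is real exactly on the real part $\Gamma$ of the curve. This consists of an oval $\Gamma_1$ over $[e_0,e_1]$ and a branch $\Gamma_2$ over $[e_2,\infty)$.

On $\Gamma_1$, $p\in\mathbb R/K\mathbb Z$ is a coordinate and $E=E_1(p)$. On $\Gamma_2$ we lift $p$ to a coordinate in $\mathbb R$, equal to $K/2$ at $(e_2,0)$, and write $E=\epsilon(p)$. Then $\epsilon(K-p)=\epsilon(p)$ and $E_2(p)=\min_n\epsilon(p+nK)$.

On $\Gamma$ we take $\psi_{P^*}=\bar\psi_P$. Then
$$\psi_P'\bar\psi_P-\psi_P\bar\psi_P'=ic_P,\qquad \langle\psi_P\bar\psi_Q\rangle=\delta_{PQ}\quad\text{if }p_P\equiv p_Q\pmod K.\tag{4}$$

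Define a bijection $\kappa:\Gamma\to\mathbb R$ as follows. On $\Gamma_1$, $\kappa_P$ is the representative of $p_P$ in $[-K/2,K/2)$. On $\Gamma_2$, $\kappa_P=p_P$ if $s\ge0$ and $\kappa_P=p_P-K$ if $s<0$. With suitable phases, (3) gives, as $|\kappa_P|\to\infty$,
$$\psi_P=e^{i\kappa_Px}+O(|\kappa_P|^{-1}),\qquad E_P=\kappa_P^2+O(1),\qquad c_P=2\kappa_P+o(1).\tag{5}$$

We need two monotonicity properties.

**Lemma 1.** (i) The function $\epsilon$ is strictly convex.

(ii) If $E_Q-E_P\in\mathbb R\setminus\{0\}$ and $\operatorname{Im}p_P=\operatorname{Im}p_Q\ne0$, then $\operatorname{Im}s_P\ne\operatorname{Im}s_Q$.

*Proof.* The number $e_*$ is the mean of $E$ over the gap with weight $|R(E)|^{-1/2}$. Since $(E-e_0)^{-1/2}$ decreases, $e_1<e_*<m:=(e_1+e_2)/2$.

(i) For $E>e_2$,
$$\frac{d}{dE}\log|c|=\frac12\sum_j\frac1{E-e_j}-\frac1{E-e_*}>\frac1{E-m}-\frac1{E-e_*}>0 .$$
So $c=\epsilon'$ increases strictly along $\Gamma_2$.

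(ii) Using $P\mapsto P^*$ and complex conjugation, we may assume that both points have $\operatorname{Im}E\ge0$ and $\operatorname{Im}p=h>0$. We have
$$\nu(E):=\frac{ds}{dp}=\frac{R'(E)}{E-e_*}=3(E+e_*)+\frac{R'(e_*)}{E-e_*}.$$
The convex function $R'$ is negative at $e_1$ and at $m$, so $R'(e_*)<0$. Hence $\operatorname{Im}\nu>0$ in the upper half-plane, and $\nu$ increases on each real half-line ending at $e_*$. In particular, $\operatorname{Im}s$ increases strictly along the line $\operatorname{Im}p=h$ away from the slit.

If $h\le h_*$, let $E_l(h)\le E_r(h)$ be the points of the gap with $\operatorname{Im}p=h$. The jump across the slit is
$$j(h)=\operatorname{Im}\big(s(E_r)-s(E_l)\big).$$
It vanishes at $0$ and $h_*$, and $j'=\nu(E_r)-\nu(E_l)$ is decreasing. So $j\ge0$. Thus $\operatorname{Im}s$ increases strictly along the whole line, including across the slit, since strict concavity gives $j>0$ on $(0,h_*)$. ∎

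## 3. The KP-I spectrum

Fix $\gamma$ and $\ell\ge0$. A *resonance* is a pair of distinct points $(P,Q)$ of the curve with
$$E_Q-E_P=\ell,\qquad p_Q-p_P\equiv\gamma\pmod K .$$
It is *real* if $P,Q\in\Gamma$. A real resonance is *upper* if $P,Q\in\Gamma_2$, and *lower* otherwise. For $\ell=0$ we use only real resonances. Put
$$f_{PQ}=\psi_{P^*}\psi_Q,\qquad W_{PQ}=f_{PQ}' .$$

### Products of solutions

For $a\in S(E)$ and $b\in S(E+\ell)$, let $f=ab$ and $w=a'b-ab'$. Differentiation gives
$$w'=\ell f,\qquad f'''+(4U+4E+2\ell)f'+2U'f+\ell w=0,\tag{6}$$
$$bB_Ua+aB_Ub=-f'''-6Uf'-3\ell w.\tag{7}$$
We have $f_{PQ}\in L^2_\gamma$: the zero mean condition follows from (6) if $\ell>0$, and from (4) if $\ell=0$.

Define
$$\mathcal RW=W''+4UW+2U'\partial_x^{-1}W+\ell^2\partial_x^{-2}W,$$
with the mean subtracted if $\gamma\in K\mathbb Z$. By (6) and (7),
$$\mathcal AW_{PQ}=4i(s_Q-s_P)W_{PQ},\qquad \mathcal RW_{PQ}=-(4E_P+2\ell)W_{PQ}.\tag{8}$$

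For $\ell>0$, (6) is a fourth-order equation for $w$. The map $a\otimes b\mapsto w$ is an isomorphism from $S(E)\otimes S(E+\ell)$ onto its solution space, because $w,w',w'',w'''$ at one point determine $ab,a'b,ab',a'b'$ linearly. No nonzero constant solves this equation. Together with (8), this shows that **for $\ell>0$ the $W_{PQ}$ are linearly independent**.

On $L^2_\gamma$ consider the bounded, nondegenerate Hermitian form
$$[W,\tilde W]=i\big\langle W\,\overline{\partial_x^{-1}\tilde W}\big\rangle .$$
Integration by parts shows that $\mathcal A$ is skew and $\mathcal R$ is symmetric for this form. Both operators have compact resolvent.

**Lemma 2.** For real resonances, $[W_{PQ},W_{\tilde P\tilde Q}]=\frac12(c_P-c_Q)\,\delta_{P\tilde P}\delta_{Q\tilde Q}$.

*Proof.* Let $f=f_{PQ}$ and $F=\overline{f_{\tilde P\tilde Q}}$. The left side is $\frac i2\langle f'F-fF'\rangle$. Put
$$\omega_1=\bar\psi_P'\psi_{\tilde P}-\bar\psi_P\psi_{\tilde P}',\qquad \omega_2=\psi_Q'\bar\psi_{\tilde Q}-\psi_Q\bar\psi_{\tilde Q}' .$$
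Then
$$f'F-fF'=\omega_1\psi_Q\bar\psi_{\tilde Q}+\omega_2\bar\psi_P\psi_{\tilde P},\qquad (\omega_1\omega_2)'=(E_{\tilde P}-E_P)(f'F-fF').$$
Since $\omega_1\omega_2$ is periodic, the claim holds if $E_{\tilde P}\ne E_P$. Otherwise $\omega_1=-ic_P\delta_{P\tilde P}$ and $\omega_2=ic_Q\delta_{Q\tilde Q}$, and (4) gives the claim. ∎

### Reduction to two dimensions

By Lemma 1(i) and (5), for each nonzero $\xi\in\gamma+K\mathbb Z$ the equation $\epsilon(p+\xi)-\epsilon(p)=\ell$ has exactly one solution $p$. These solutions give all upper resonances, and each has $c_P\neq c_Q$. Denote the corresponding functions by $f_\xi,W_\xi$, and set
$$Z=\{W\in L^2_\gamma:[W,W_\xi]=0\text{ for all }\xi\}.$$

**Lemma 3.** The space $Z$ has dimension two, and the form is nondegenerate on it. It is invariant under $\mathcal A$ and $\mathcal R$. It contains every generalized eigenvector of $\mathcal A$ with non-imaginary eigenvalue.

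*Proof.* For large $|\xi|$, the points $p$ and $p+\xi$ lie on opposite sides of $K/2$, and $|\kappa_P|,|\kappa_Q|\sim|\xi|/2$. By (5),
$$f_\xi=e^{i(\xi+K\operatorname{sgn}\xi)x}+O(|\xi|^{-1}).$$
These exponentials form the Fourier basis of $L^2_\gamma$ with exactly two elements removed. So the map $JW=(\langle W\bar f_\xi\rangle)_\xi$, into square summable sequences, is a Hilbert–Schmidt perturbation of a surjection with two-dimensional kernel. Hence $J$ is Fredholm of index two.

By Lemma 2, the range of $J$ contains all finite sequences. The range is closed, so $J$ is onto and $Z=\ker J$ has dimension two. The space $Z+\operatorname{span}\{W_\xi\}$ is the preimage of the finite sequences, so it is dense. An element of $Z$ orthogonal to $Z$ for the form is therefore zero.

By (8), each $W_\xi$ is an eigenvector of $\mathcal A$ with imaginary eigenvalue $\lambda_\xi$. Thus
$$[(\mathcal A-z)W,W_\xi]=(\lambda_\xi-z)[W,W_\xi].$$
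Iterating this identity proves the last assertion. The identity also shows that the resolvent maps $Z$ into $Z$, hence onto $Z$. So $Z$ lies in the domain of $\mathcal A$ and is invariant. The same argument applies to $\mathcal R$. ∎

By Lemma 2, lower resonances give mutually orthogonal elements of $Z$. Linear independence and nondegeneracy then give:

(★) *If $\ell>0$ and there are at least two lower resonances, then there are exactly two. They give a basis of $Z$, and both have $c_P\ne c_Q$.*

### Proof of Theorem 1

Let $\ell>0$. Lower resonances correspond to solutions of
$$E_1(p+\gamma)-E_1(p)=\ell\quad(p\in\mathbb R/K\mathbb Z),\qquad\text{or}\qquad \epsilon(p+\gamma)-E_1(p)=\ell\quad(p\in\mathbb R).\tag{9}$$
The first left side has mean zero and maximum $\ell_-$. The second has minimum $\ell_+>0$ and tends to $+\infty$ at both ends. So lower resonances exist exactly when $\ell\le\ell_-$ or $\ell\ge\ell_+$. There are at least two when either inequality is strict.

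If $\ell_+\le\ell_-$, take $\ell=\ell_+$. Both equations in (9) then have solutions, and a solution of the second is a minimum point, so it has $c_P=c_Q$. This contradicts (★). Hence $\ell_-<\ell_+$.

By Lemma 3, the two eigenvalues of $\mathcal A|_Z$ are either both imaginary or form a pair $\lambda,-\bar\lambda$ off the imaginary axis. All other eigenvalues are imaginary. If $\ell\notin(\ell_-,\ell_+)$, a lower resonance gives an imaginary eigenvalue of $\mathcal A|_Z$, so the whole spectrum is imaginary.

Now let $\ell_-<\ell<\ell_+$. Take an eigenvector $W\in Z$ of $\mathcal R$, and write its eigenvalue as $-(4E+2\ell)$. Then $w=\ell\partial_x^{-2}W$ solves (6), after adding a constant if $\gamma\in K\mathbb Z$. So $w$ corresponds to an eigenvector of $T_E\otimes T_{E+\ell}$ with eigenvalue $e^{i\gamma L}$. In particular there is a resonance $(P,Q)$ with $E_P=E$.

Suppose this resonance is real. Then it is upper, so $E+\ell>e_2$ and $T_{E+\ell}$ is diagonal in the basis $\psi_Q,\psi_{Q^*}$. Each eigenspace of $T_E$ is spanned by members of $\{\psi_P,\psi_{P^*}\}$. Hence $W$ is a linear combination of the $W_\xi$. By Lemma 2 this is impossible for $0\ne W\in Z$.

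Therefore $\operatorname{Im}p_P=\operatorname{Im}p_Q\neq0$. By Lemma 1(ii), the eigenvalue $4i(s_Q-s_P)$ of $\mathcal A$ is not imaginary. ∎

We record a completeness statement for later use.

**Lemma 4.** Suppose $\ell=0$, or $\ell>0$ and $\ell\notin[\ell_-,\ell_+]$. Then every real resonance has $c_P\ne c_Q$, and at most two are lower.

Moreover, let $W\in L^2_\gamma$ satisfy $\langle W\psi_P\bar\psi_Q\rangle=0$ for all real resonances. Then $W=0$, unless $\ell=0$ and $\gamma\in K\mathbb Z$. In that case the extra condition $\langle WU\rangle=0$ implies $W\in\mathbb CU'$.

*Proof.* The condition on $W$ says that $[W,W_{PQ}]=0$ for all real resonances. In particular $W\in Z$. For $\ell>0$, apply (★) and nondegeneracy.

For $\ell=0$, a real resonance has $Q=P^*\ne P$, so $c_Q=-c_P\ne0$. If $\gamma\notin K\mathbb Z$, there are exactly two lower resonances, given by $2p_Q\equiv\gamma$. By Lemma 2 they give a basis of $Z$, so $W=0$.

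If $\gamma\in K\mathbb Z$, there are no lower resonances. Averaging (6) gives $\langle U'f_\xi\rangle=0$, so $U'\in Z$. The functional $[W,U']=i\langle WU\rangle$ is nonzero on $Z$ and vanishes at $U'$. Its kernel in $Z$ is therefore $\mathbb CU'$. ∎

## 4. Nonlinear instability: proof of Theorem 2(a)

We construct an exact solution, following Zakharov's idea for the line soliton [Z].

We use the binary Darboux transformation [MS] in the following form. Suppose $\mathcal L_U\Psi=0$ and $\Psi_t=B_U\Psi$, that $\Psi$ and its derivatives decay exponentially as $x\to-\infty$, and that $\tau=\int_{-\infty}^x|\Psi|^2>0$. Then $u=U+2\partial_x^2\log\tau$ solves $(u_t+6uu_x+u_{xxx})_x=3u_{yy}$.

Section 3 provides a nonreal resonance $(P,Q)$ for $(\gamma,\ell)$, with $\lambda=4i(s_Q-s_P)\notin i\mathbb R$. Since $\gamma X\in2\pi\mathbb Z$, translation by $X$ multiplies $\psi_P$ and $\psi_Q$ by the same number $\rho$. Passing to $(P^*,Q^*)$ if necessary, we have $|\rho|>1$.

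Take $\Psi=e^{-iE_Py+4is_Pt}\psi_P+e^{-iE_Qy+4is_Qt}\psi_Q$. This gives
$$u=U+2\partial_x^2\log\int_{-\infty}^x\big|\psi_P(x')+e^{\lambda t-i\ell y}\psi_Q(x')\big|^2dx' .$$
The integral is positive and $Y$-periodic, and it is multiplied by $|\rho|^2$ under $x\mapsto x+X$. So $u$ is smooth on $\mathbb T_{X,Y}$, has $x$-mean $\langle U\rangle$, and solves (1).

Let $\tau_P=\int_{-\infty}^x|\psi_P|^2$ and $U_P=U+2(\log\tau_P)''$, and define $U_Q$ likewise. In the two directions of time, $u$ converges in $C^\infty$ to $U_P$ and $U_Q$.

These limits are translates of $U$. Indeed, let $H\phi=z\phi$, where $\phi\neq0$ has a Floquet multiplier of modulus one. Differentiation shows that
$$\tilde\phi=\phi-\frac{\psi_P}{\tau_P}\int_{-\infty}^x\bar\psi_P\phi$$
solves $H_{U_P}\tilde\phi=z\tilde\phi$, with the same multiplier. It is nonzero because $\phi$ is not a multiple of $\psi_P$. So the $L$-periodic potentials $U$ and $U_P$ have the same Hill discriminant on an interval, hence everywhere. Hochstadt's theorem applies, and likewise for $U_Q$.

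Finally, as $\zeta=e^{\lambda t}\to0$,
$$u=U_P+4\operatorname{Re}\big(\zeta e^{-i\ell y}\chi''\big)+O(|\zeta|^2),\qquad \chi=\tau_P^{-1}\int_{-\infty}^x\bar\psi_P\psi_Q .$$
The $X$-periodic function $\chi$ is not constant, since $\psi_Q$ is not a multiple of $\psi_P$. So $u(t_0)$ depends on $y$ for some $t_0$. The data $u(-n)$ converge to a translate of $U$, and they all evolve into $u(t_0)$. This proves instability. ∎

## 5. Nonlinear stability: proof of Theorem 2(b)

The energy space embeds compactly in $L^3$. This follows from the Hausdorff–Young and Hölder inequalities, since $\sum_{\xi\ne0,\eta}(\xi^2+\eta^2/\xi^2)^{-3}<\infty$ over the dual lattice.

### Step 1. A limiting direction

Suppose the theorem fails. By continuity in time, there are solutions $u_n$, numbers $\varepsilon_n\to0$ with $d(u_n(0))=o(\varepsilon_n)$, and first times $t_n$ at which $d(u_n(t_n))=\varepsilon_n$. After translating,
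$$u_n(t_n)=U+\varepsilon_nv_n,\qquad \|v_n\|_{\mathcal E}=1,\qquad (v_n,U')_{\mathcal E}=0 .$$
Along a subsequence, $v_n\to v$ weakly in $\mathcal E$ and strongly in $L^3$.

Let $F$ be a conserved, translation invariant $C^2$ functional defined near the orbit of $U$. Taylor's formula and $F(u_n(t_n))=F(u_n(0))$ give
$$F'(U)v=0,\qquad\text{and}\qquad F''(U)(v_n,v_n)\to0\ \text{ if }F'(U)=0 .\tag{10}$$
Taking $F=\langle u\rangle$ and $F=\langle u^2\rangle$ gives $\langle v\rangle=\langle Uv\rangle=0$.

The energy $\langle u_x^2+3(\partial_x^{-1}u_y)^2-2u^3\rangle$, plus a multiple of $\langle u\rangle$, is critical at $U$. For this functional, (10) gives $\langle(1+6U)v^2\rangle=1$. Hence $v\ne0$.

We will show that $v\in\mathbb RU'$. This contradicts $(v,U')_{\mathcal E}=0$.

### Step 2. Conserved eigenvalues

Fix $P\in\Gamma$. For small $h>0$, let $P_h$ be the nearby point of the curve with quasimomentum $p=p_P+ih$, and put $E_h=E_{P_h}$. Let $\mathcal L_u$ act on $e^{ipx}L^2(\mathbb T_{X,Y})$, normed by the periodic factor.

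The free symbol $\eta+(\xi+p)^2$ has imaginary part $2h(\xi+p_P)$. Therefore
$$\sum_{\xi,\eta}\big(1+|\eta+(\xi+p)^2|\big)^{-3}<\infty .$$
So the domain of $\mathcal L_0$ embeds compactly in $L^6$, and multiplication by $u\in L^3$ is relatively compact. The symbol also controls $(|\xi|+|\eta|)^{1/2}$ at infinity, so eigenfunctions are smooth when $u$ is smooth.

Let $H(p)$ denote $H$ on $e^{ipx}L^2(\mathbb R/X\mathbb Z)$. On the mode $e^{-i\ell y}$, $\ell\in\frac{2\pi}Y\mathbb Z$, the operator $\mathcal L_U$ equals $H(p)-\ell$. It thus has only countably many eigenvalues. By the Fredholm alternative it has compact resolvent.

The eigenvalue $E_h$ of $H(p)$ is algebraically simple, because $|e^{ipX}|\ne1$ and $\langle\psi_{P_h}\psi_{P_h^*}\rangle=1$. Let $\Delta$ be the Hill discriminant over the period $X$. Then $E_h+\ell$ is an eigenvalue of $H(p)$ only if $\Delta(E_h+\ell)=\Delta(E_h)$. The entire function $\Delta$ has no nonzero real period, since it tends to $+\infty$ at $-\infty$. So for all but countably many small $h$, $E_h$ is a simple eigenvalue of $\mathcal L_U$. We use only such $h$.

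This eigenvalue continues to an analytic, translation invariant function $\Lambda(u)$ on an $L^3$ neighborhood of the orbit. It is conserved. Indeed, if $\phi,\phi^*$ are normalized right and left eigenfunctions, (2) gives $\dot\Lambda=\langle\phi^*[B_u,\mathcal L_u]\phi\rangle=0$.

The gradient of $\Lambda$ at $U$ is $-\psi_{P_h}\psi_{P_h^*}$. By (3), the conserved functional
$$F(u)=\Lambda(u)+\frac{E_h\langle u\rangle-\frac14\langle u^2\rangle}{E_h-e_*}$$
is critical at $U$. Its Hessian is continuous on $L^3$, so (10) gives $F''(U)(v,v)=0$.

Write $v=\sum_\ell v_\ell(x)e^{-i\ell y}$. Let $G_\ell=(H(p)-E_h-\ell)^{-1}$, with the reduced resolvent for $\ell=0$. Second-order perturbation theory turns the last identity into
$$\sum_\ell\big\langle\psi_{P_h^*}\bar v_\ell\,G_\ell(v_\ell\psi_{P_h})\big\rangle=-\frac{\langle v^2\rangle}{4(E_h-e_*)}.\tag{11}$$

### Step 3. The limit $h\to0$

For $P,Q\in\Gamma$, write $P\sim Q$ if $p_Q-p_P\in\frac{2\pi}X\mathbb Z$ and $E_Q-E_P\in\frac{2\pi}Y\mathbb Z$. This is an equivalence relation. By the hypothesis and Lemma 4, distinct equivalent points have distinct velocities $c$. For $P\sim Q$ put
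$$b_{PQ}=\langle v_{E_Q-E_P}\,\psi_P\bar\psi_Q\rangle=\overline{b_{QP}} .$$
We claim that for every $P\in\Gamma$,
$$\sum_{Q\sim P,\ Q\ne P}\frac{|b_{PQ}|^2}{c_Q-c_P}=0 .\tag{12}$$

Multiply (11) by $ih$ and let $h\to0$. The right side tends to zero.

Fix $\ell$. The eigenvalues of $H(p)$ near $E_P+\ell$ are the numbers $E_{Q_h}=E_Q+ihc_Q+O(h^2)$, where $Q\sim P$ and $E_Q=E_P+\ell$. There are at most two, and they are distinct for small $h>0$. Their spectral projections are $\psi_{Q_h}\langle\psi_{Q_h^*}\,\cdot\,\rangle$, which converge as $h\to0$. The remaining part of $G_\ell$ stays bounded. So the $\ell$-th term converges to the terms of (12) with $E_Q=E_P+\ell$.

To pass to the limit in the sum, it suffices to prove $\|G_\ell\|\le C/h$ uniformly for large $|\ell|$ and small $h$. For large negative $\ell$ this holds because $\operatorname{Re}H(p)$ is uniformly bounded below.

For large positive $\ell$, put $z=E_h+\ell$ and $s=\sqrt{R(z)}$. By (3), the Cauchy kernel of $H-z$ is
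$$k(x,x')=\frac{\sqrt{(z-V(x))(z-V(x'))}}{s}\,\sin\int_{x'}^x\frac{s}{z-V}.$$
Since $|\operatorname{Im}z|\le Ch$, we have $|\operatorname{Im}(s/(z-V))|\le Ch\ell^{-1/2}\le h/2$. Hence $|k(x,x')|\le Ce^{h|x-x'|/2}$. Functions in our space are $e^{-hx}$ times a function of periodic modulus. Therefore
$$G_\ell f(x)=\int_x^\infty k(x,x')f(x')\,dx',$$
and Young's inequality gives the bound. Dominated convergence proves (12).

### Step 4. The coefficients vanish

Fix an equivalence class. Its numbers $\kappa_P$ are distinct and lie in one coset of $\frac{2\pi}X\mathbb Z$. By (5), its distinct velocities are uniformly separated. Also by (5), with $\ell=E_Q-E_P$,
$$|b_{PQ}|\le|\hat v_\ell(\kappa_Q-\kappa_P)|+C\|v_\ell\|\Big(\frac1{1+|\kappa_P|}+\frac1{1+|\kappa_Q|}\Big).$$
A given value of $(\kappa_Q-\kappa_P,\ell)$ comes from at most three upper and two lower resonances, after ordering the pair by energy. For fixed $P$, each $\ell$ comes from at most two points $Q$. Hence $\sum_{P\ne Q}|b_{PQ}|^2<\infty$ over the class.

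We may therefore sum (12) over all $P$ in the class with $c_P\le c_0$, for any real $c_0$. The terms with $c_Q\le c_0$ cancel by antisymmetry. This leaves
$$\sum_{c_P\le c_0<c_Q}\frac{|b_{PQ}|^2}{c_Q-c_P}=0 .$$
All terms are nonnegative and $c_0$ is arbitrary. So $b_{PQ}=0$ whenever $P\sim Q$ and $P\ne Q$.

For $\ell\ge0$, decompose $v_\ell$ into its $N$ components in $L^2_\gamma$, with $\gamma\in\frac{2\pi}X\mathbb Z$ modulo $K$. This is possible because every $v_\ell$ has mean zero. Each component satisfies the hypothesis of Lemma 4. Since $\langle Uv\rangle=0$, we get $v\in\mathbb RU'$, the required contradiction. ∎

## 6. KP-II: proof of Theorem 3

We combine a bound on volume growth for the heat operator with the sharp Lieb–Thirring inequality. A similar combination appears in estimates of attractor dimensions [T]. Here the sharp constant forces equality.

For real $u\in L^2(\mathbb T_{X,Y})$ and real $p$, let $M_u(p)$ be the map $\psi(\cdot,0)\mapsto\psi(\cdot,Y)$ for
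$$\psi_y=\psi_{xx}+u\psi,\qquad \psi(x+X,y)=e^{ipX}\psi(x,y).$$
Write $u^y=u(\cdot,y)$, and $\langle\cdot\rangle_y$ for the mean in $y$.

**Lemma 5.** (i) $M_u(p)$ is compact. If $u_n\rightharpoonup u$ in $L^2$, then $M_{u_n}(p)\to M_u(p)$ in norm.

(ii) Smooth KP-II solutions conserve the nonzero eigenvalues of $M_u(p)$, with algebraic multiplicities.

(iii) Any $n$ nonzero eigenvalues, counted with multiplicity, satisfy
$$\frac1Y\log|\mu_1\cdots\mu_n|\le-\Big\langle\sum_{j\le n}\lambda_j(u^y,p)\Big\rangle_y .$$

*Proof.* (i) Put $m(y)=\|u^y\|$, so that $m\in L^2(0,Y)$. Since $H^1\subset L^\infty$ in one dimension, we have the a priori estimates
$$\frac d{dy}\|\psi\|^2+\|\psi_x\|^2\le C(1+m^2)\|\psi\|^2,\qquad \frac d{dy}\|\psi_x\|^2\le Cm^2\|\psi\|_{H^1}^2 .$$
Galerkin approximation gives a unique solution in $L^2_yH^1_x\cap H^1_yH^{-1}_x$. Starting the second estimate at a point where the first controls the $H^1$ norm shows that $M_u:L^2\to H^1$ is bounded. All these bounds are uniform for bounded $\|u\|$. In particular $M_u$ is compact.

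Suppose $u_n\rightharpoonup u$, and take initial values $f_n\rightharpoonup f$. By the Aubin–Lions lemma, the solutions $\psi_n$ are precompact in $L^2_{x,y}$. So we can pass to the limit in $u_n\psi_n$, and uniqueness identifies the limit. The $H^1$ bound then gives $M_{u_n}f_n\to M_uf$ strongly. Since $M_u$ is compact, this implies convergence in norm.

(ii) If $\mathcal L_u\psi=0$, then (2) gives $\mathcal L_u(\psi_t-B_u\psi)=0$. Hence $\partial_tM_u=[B_u|_{y=0},M_u]$. The operator $M_u$ has a smooth kernel, so all traces $\operatorname{tr}M_u^n$ are constant. Therefore $\det(1-zM_u)$ is constant.

(iii) Evolve a basis of an $n$-dimensional invariant subspace with these eigenvalues. Let $D(y)$ be its Gram determinant. Then $D(Y)=|\mu_1\cdots\mu_n|^2D(0)>0$, so $D>0$ on $[0,Y]$. For almost every $y$, $-\frac12(\log D)'$ is the trace of the quadratic form of $H_{u^y}$ on the evolved subspace. By the min–max principle, this trace is at least $\sum_{j\le n}\lambda_j(u^y,p)$. Integrate in $y$. ∎

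For a real $X$-periodic $r\in L^2$ define
$$\Sigma_\beta(r,\mu)=\frac1{2\pi}\int_0^{2\pi/X}\sum_j\big(\mu-\lambda_j(r,p)\big)_+^\beta\,dp,\qquad \delta_r(\mu)=\frac3{16}\langle(\mu+r)^2\rangle-\Sigma_{3/2}(r,\mu).$$

The sharp Lieb–Thirring inequality [LT] states that the negative eigenvalues $\lambda_j$ of $-\partial_x^2-W$ on the line satisfy $\sum|\lambda_j|^{3/2}\le\frac3{16}\int W^2$. Apply it to $W=(\mu+r)1_{[0,nX]}$ and compare with the Dirichlet problem on $[0,nX]$. Dividing by $nX$ and letting $n\to\infty$ gives its known periodic form (see also [FGL]):
$$\delta_r(\mu)\ge0 .\tag{13}$$

**Lemma 6.** If $q\in H^{1/2}$, then $\liminf_{\mu\to\infty}\sqrt\mu\,\delta_q(\mu)=0$.

*Proof.* Adding a constant to $q$ only shifts $\mu$, so assume $H_q\ge0$. Let $b$ be a standard Brownian bridge on $[0,1]$, and for $\theta>0$ put
$$A=\theta\int_0^1q(x+\sqrt{2\theta}\,b_t)\,dt .$$
By the Feynman–Kac formula, the diagonal of the kernel of $e^{-\theta H_q}$ on the line is $(4\pi\theta)^{-1/2}\,\mathbb Ee^A$. Consequently
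$$\int_0^\infty e^{-\theta\mu}\delta_q(\mu)\,d\mu=\frac3{8\theta^3}\Big\langle1+\theta q+\frac{\theta^2q^2}2-\mathbb Ee^A\Big\rangle .$$
We have $e^A\ge1+A+A^2/2+A^3/6$. Moreover $\langle\mathbb EA\rangle=\theta\langle q\rangle$ and $\langle\mathbb E|A|^3\rangle\le\theta^3\langle|q|^3\rangle$. Increments of $b$ are Gaussian with variance at most $1/4$, so
$$\langle\mathbb EA^2\rangle\ge\theta^2\sum_\xi|\hat q(\xi)|^2e^{-\theta\xi^2/4}.$$
The Laplace transform is therefore at most
$$\frac C\theta\sum_\xi|\hat q(\xi)|^2\min(1,\theta\xi^2)+C\langle|q|^3\rangle .$$
Since $\theta^{-1/2}\min(1,\theta\xi^2)\le|\xi|$, dominated convergence shows that this is $o(\theta^{-1/2})$ as $\theta\to0$. By (13), a positive lower limit of $\sqrt\mu\,\delta_q$ would make the transform at least $c\,\theta^{-1/2}$. ∎

**Proposition 7 (rigidity).** Let $q\in H^{1/2}$ and $u\in L^2(\mathbb T_{X,Y})$ be real, with $\langle u\rangle=\langle q\rangle$ and $\|u\|\le\|q\|$. Suppose $M_u(p)$ and $M_q(p)$ have the same nonzero eigenvalues, with multiplicities, for all real $p$. Then $u$ is independent of $y$, $u\in\operatorname{Iso}(q)$, and $\|u\|=\|q\|$.

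*Proof.* The eigenvalues of $M_q(p)$ are $e^{-Y\lambda_j(q,p)}$. By Lemma 5(iii), for real $E$,
$$\sum_j(E-\lambda_j(q,p))_+=\max_{n\ge0}\sum_{j\le n}(E-\lambda_j(q,p))\le\Big\langle\sum_j(E-\lambda_j(u^y,p))_+\Big\rangle_y .$$
Hence
$$\Phi(E):=\langle\Sigma_1(u^y,E)\rangle_y-\Sigma_1(q,E)\ge0 .$$
We have the identity $\Sigma_{3/2}(r,\mu)=\frac34\int_{-\infty}^\mu(\mu-E)^{-1/2}\Sigma_1(r,E)\,dE$. Applying (13) to each $u^y$ and using $\langle u\rangle=\langle q\rangle$ gives
$$\frac34\int_{-\infty}^\mu\frac{\Phi(E)}{\sqrt{\mu-E}}\,dE+\frac3{16}\big(\|q\|^2-\|u\|^2\big)\le\delta_q(\mu).$$
Both terms on the left are nonnegative. Multiply by $\sqrt\mu$, and apply Lemma 6 and Fatou's lemma. We obtain $\|u\|=\|q\|$ and $\Phi=0$ almost everywhere.

Let $E_0=\lambda_1(q,0)$, the bottom of the spectrum of $H_q$. For $E<E_0$ we have $\Sigma_1(q,E)=0$. Since $\Phi=0$, it follows that $H_{u^y}\ge E_0$ for almost every $y$.

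The operator $M_u(0)$ has the eigenvalue $e^{-YE_0}$. So there is a nonzero doubly periodic $\phi$ with $\phi_y=-(H_{u^y}-E_0)\phi$. Integrating $\frac d{dy}\|\phi\|^2$ over a period shows that the nonnegative form of $H_{u^y}-E_0$ vanishes at $\phi(\cdot,y)$ for almost every $y$. Hence $(H_{u^y}-E_0)\phi=0$ and $\phi_y=0$.

Thus $\phi(x)$ is a periodic ground state, so it has no zeros. Therefore $u=-E_0-\phi''/\phi$ is independent of $y$. Now $M_u(p)=e^{-YH_u}$ on functions with multiplier $e^{ipX}$, which gives $u\in\operatorname{Iso}(q)$. ∎

*Proof of Theorem 3.* Suppose there are smooth solutions with $u_n(0)\to q$ in $L^2$ and $\operatorname{dist}(u_n(t_n),\operatorname{Iso}(q))>\varepsilon$. The mean and the $L^2$ norm are conserved. Along a subsequence, therefore, $u_n(t_n)\rightharpoonup u$ with $\langle u\rangle=\langle q\rangle$ and $\|u\|\le\|q\|$.

Nonzero eigenvalues of compact operators, with their multiplicities, are continuous under norm convergence. By Lemma 5(i) and (ii), $M_u(p)$ and $M_q(p)$ have the same nonzero eigenvalues for every $p$. Proposition 7 gives $u\in\operatorname{Iso}(q)$ and
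$$\|u\|=\|q\|=\lim\|u_n(t_n)\| .$$
So $u_n(t_n)\to u$ strongly, a contradiction.

For $q=U$ and $X=NL$, Hochstadt's theorem identifies $\operatorname{Iso}(q)$ with the set of translates of $U$. ∎
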